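\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\s}[1]{\langle #1\rangle}
\newcommand{\sm}{\setminus}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}

\title{Matroid matching in vector spaces of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

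\begin{abstract}
We prove that every family of two-dimensional subspaces of a vector space has a strongly maximal independent subfamily. This gives the structural form of Lov\'asz's matroid matching theorem with no restriction on the field or on the cardinality. As a consequence, Mader's path-packing theorem extends to all infinite graphs, which proves a conjecture of Jo\'o.
\end{abstract}
\maketitle

\section{Introduction}

A member $I$ of a family of sets is \emph{strongly maximal} if $|J\sm I|\le |I\sm J|$ for every member $J$. Several min-max theorems extend to infinite structures with this notion of optimality. Aharoni proved that strongly maximal matchings exist in bipartite graphs \cite{A84} and later in all graphs \cite{A88}. Aharoni and Berger \cite{AB} proved the same for systems of disjoint paths between two vertex sets, settling the Erd\H{o}s--Menger conjecture.

For the common independent sets of two finitary matroids, the corresponding statement is the Matroid Intersection Conjecture of Nash-Williams. Aharoni and Ziv \cite{AZ} reduced it to a Hall-type statement. Jo\'o proved the countable case \cite{J21}, and showed that in every cardinality the Hall-type condition implies finite matchability \cite{J24}. A proof for all finitary matroids is announced in the preprint \cite{Alam}, which we do not use.

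In the finite theory, Lov\'asz found a common framework for graph matching, disjoint paths and the intersection of linear matroids. Let $L$ be a family of two-dimensional subspaces, called \emph{lines}, of a vector space $V$. A \emph{matching} is a subfamily whose sum is direct. We write $\s I$ for the span of $I$.

\begin{theorem}[Lov\'asz, \cite{L80a}]\label{t:lovasz}
If $L$ is finite, then the maximum size of a matching is the minimum of
\[ \dim T+\sum_j\Big\lfloor \tfrac12\dim\big((\s{L_j}+T)/T\big)\Big\rfloor \]
over all subspaces $T$ of $V$ and all partitions $(L_j)$ of $L$.
\end{theorem}

This framework also contains Mader's theorem on packing $T$-paths \cite{Mader}; see \cite{L80b} and \cite[Chapter 73]{Sch}. A \emph{$T$-path} joins two distinct vertices of $T$ and has no inner vertex in $T$. Jo\'o proposed the following infinite version.

\begin{conjecture}[{\cite[Conjecture 1.5]{JLC}}]\label{c:joo}
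For every graph $G$ and every $T\subseteq V(G)$ there is a strongly maximal system of edge-disjoint $T$-paths. The same holds for vertex-disjoint and for internally vertex-disjoint $T$-paths.
\end{conjecture}

He treated the edge-disjoint problem in inner Eulerian graphs \cite{JLC,JLC2}, where parity obstructions do not occur. Our main result solves the linear matroid matching problem itself.

\begin{theorem}\label{t:main}
Every family of lines in a vector space has a strongly maximal matching.
\end{theorem}

The field, the dimension and the number of lines are arbitrary. The statement is false for three-dimensional subspaces, because there are $3$-uniform hypergraphs without a strongly maximal matching \cite{HR}. Theorem \ref{t:main} yields the complementary slackness conditions of Theorem \ref{t:lovasz}.

\begin{theorem}\label{t:structure}
For every family $L$ of lines in a vector space $V$ there are a matching $I$, a subspace $T$ of $V$ and a partition $(L_j)$ of $L$ such that, with $I_j=I\cap L_j$, we have $T=\bigoplus_j (T\cap\s{I_j})$ and
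\[ \dim(T\cap\s{I_j})+\dim\big((\s{L_j}+T)/(\s{I_j}+T)\big)\le1\quad\text{for every }j. \]
\end{theorem}

For a family $\cS$ of disjoint vertex sets, an \emph{$\cS$-path} is a $\bigcup\cS$-path whose ends lie in different members of $\cS$.

\begin{theorem}\label{t:mader}
For every graph and every family $\cS$ of disjoint vertex sets, there is a strongly maximal system of disjoint $\cS$-paths. In particular, Conjecture \ref{c:joo} is true.
\end{theorem}

The case $|\cS|=2$ is the Aharoni--Berger theorem for undirected graphs. When $\cS$ consists of all singletons, we get Aharoni's theorem on matchings. Neither result is used in the proof. We also obtain the conjectures of Nash-Williams and of Aharoni and Ziv for matroids representable over a common field. Our proof uses linearity, and we make no claim about non-representable matroids.

Some of our tools have predecessors. Exchanges in flowers are due to Lov\'asz \cite{L80b}. Safe matchings play the role of the waves in \cite{AZ,AB} and of Steffens' independent subgraphs \cite{Ste}. Subsection \ref{ss:finite} is a non-bipartite counterpart of \cite{J24}, from which we take the ordering by spans and the idea of a stable limit. The popular vertices and imaginary edges of \cite{AB} motivated Subsections \ref{ss:limit} and \ref{ss:promise}.

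Section \ref{s:prelim} fixes the terminology. In Section \ref{s:main} we reduce Theorem \ref{t:main} to finding a perfect matching in a ``loose'' system, and build that matching by transfinite recursion. Subsections \ref{ss:finite} and \ref{ss:hind} deal with finite changes, Subsection \ref{ss:limit} with limit steps, and Subsections \ref{ss:promise} and \ref{ss:keep} with successor steps. The other theorems are derived in Section \ref{s:app}.

\section{Notation and preliminaries}\label{s:prelim}

A \emph{system} is a vector space $V$ over a field $k$ with an indexed family $L$ of subspaces of dimension at most two, still called lines. The lines of a matching must be two-dimensional. A matching $I$ is \emph{perfect} if $\s I=V$. For a subspace $U$, the images of the lines make $V/U$ a system with the same index set. We refer to this system by writing ``mod $U$''. Let $Z(U)$ be the set of lines that are two-dimensional mod $U$.

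A \emph{circuit} is a minimal set of lines that is not a matching. If $I$ is a matching and $\dim((\s I+\ell)/\s I)=1$, then $I+\ell$ is a \emph{flower}. It contains a unique circuit $C$. For every $m\in C$, the set $I+\ell-m$ is a matching that does not span $m$. If $\ell$ is two-dimensional, then there is a relation $\sum_{c\in C}v_c=0$ with $0\ne v_c\in c$. Up to a scalar, it is the only relation among the lines of the flower.

Two sets are \emph{close} if their symmetric difference is finite. We compare the sizes of close sets after cancelling their intersection, so $|J|\ge|I|$ means $|J\sm I|\ge|I\sm J|$. For matchings, $I\trianglelefteq J$ means that they are close and $\s I\subseteq\s J$.

\begin{fact}\label{f:push}
If $I$ and $K$ are close matchings, then there is a matching $K'\trianglerighteq I$ with $I\cap K\subseteq K'\subseteq I\cup K$ and $|K'|\ge|K|$.
\end{fact}

Indeed, while some $\ell\in I$ is not spanned, add it. If a circuit arises, delete one of its lines outside $I$. We call this \emph{pushing $K$ towards $I$}.

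We use elementary submodels and stationary sets in the standard way; see \cite{Sou} and \cite[Chapter 8]{Jech}. Let $\theta=|V|+|L|+|k|+\aleph_0$. Fix regular cardinals $\theta\ll\chi_0\ll\chi$ and a well-order $<$ of $\cH(\chi)$. A \emph{model} is an elementary submodel $N$ of $(\cH(\chi),\in,<)$ of size at most $\theta$ that contains the system and $\chi_0$. Put $V_N=\s{V\cap N}$.

A basis is \emph{adapted} to a chain of subspaces if every member of the chain is spanned by a subset of it. If $\Omega\in N$ is a basis of $V$, then $V_N=\s{\Omega\cap N}$. Choosing $\Omega$ suitably gives the following.

\begin{fact}\label{f:model}
Let $N$ be a model.
\begin{enumerate}[label=(\roman*)]
\item If $U,I\in N$ and $I$ is a matching mod $U$, then $I\sm N$ is a matching mod $U+V_N$.
\item Let $(U_\gamma)_{\gamma\le\delta}\in N$ be a continuous chain of subspaces with steps of countable dimension. The image of $U_{\gamma+1}\cap(U_0+V_N)$ in $U_{\gamma+1}/U_\gamma$ is the whole quotient if $\gamma\in N$, and is zero otherwise.
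\end{enumerate}
\end{fact}

A model $N$ is \emph{approachable} if it is the union of an increasing sequence $(N_j)_{j<\delta}$ of models, where $\delta$ is a limit ordinal, $|N|\le|\delta|$, and $(N_i)_{i\le j}\in N_{j+1}$ for all $j<\delta$.

\section{The main result}\label{s:main}

\subsection{Reduction via safe matchings}

\begin{definition}
A matching $I$ is \emph{safe} if for every matching $K$ with $I\sm K$ finite, $I\cup K$ can be turned into a matching by deleting at most $|I\sm K|$ lines of $K\sm I$.
\end{definition}

For any matchings $I$ and $K$ we have the following.
\begin{equation}\label{e:local}
\parbox{0.85\textwidth}{If $I\cap K\subseteq K_0\subseteq K$ and $K_0$ spans $\s{I\sm K}\cap\s K$, then $K\sm K_0$ is a matching mod $\s{I\cup K_0}$.}
\end{equation}
Hence it suffices to test safety on matchings $K$ close to $I$. For these, the requirement is that $I\cup B$ be a matching with $|I\cup B|\ge|K|$ for some $B\subseteq K\sm I$. In particular, perfect matchings are safe.

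\begin{lemma}\label{l:safe}
The union of a chain of safe matchings is safe. If $I$ is safe and $J$ is safe mod $\s I$, then $I\cup J$ is safe. If $I$ is safe and $Z(\s I)=\emptyset$, then $I$ is strongly maximal.
\end{lemma}
\begin{proof}
Let $K$ be close to the union $I$ of the chain. Every sufficiently large member of the chain can be extended by a subset of $K\sm I$ of size at least $|K\sm I|-|I\sm K|$. One subset works for cofinally many members, and hence for $I$.

For the second statement, first insert $I$ into $K$ and then insert $J$. Each line of $J$ deleted in the first step is restored in the second at the cost of at most one further deletion.

Finally, suppose $|K\sm I|>|I\sm K|$. Then some line of $K$ can be added to $I$. This follows from safety if $I\sm K$ is finite, and from \eqref{e:local} otherwise.
\end{proof}

\begin{definition}
A subspace $U$ is \emph{closed} if only the empty matching is safe mod $U$, and \emph{full} if $U+\s{Z(U)}=V$. It is \emph{loose} if it is closed and full. It is \emph{good} if $U+\s I$ is loose for some matching $I$ mod $U$. The system is \emph{loose} if $0$ is loose. A matching $I$ is \emph{saturated} mod $U$ if it is safe mod $U$ and $U+\s I$ is closed.
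\end{definition}

Whether $U$ is closed depends only on the family of matchings mod $U$. If $U+\s I$ is good for some matching $I$ mod $U$, then $U$ is good. By Lemma \ref{l:safe} and Zorn's lemma, every safe matching extends to a saturated one.

\begin{lemma}\label{l:perfect}
Every loose system has a perfect matching.
\end{lemma}

\begin{claim}\label{c:reduction}
Lemma \ref{l:perfect} implies Theorem \ref{t:main}.
\end{claim}
\begin{proof}
Let $I$ be saturated and let $Z=Z(\s I)$. The space $\s{I\cup Z}/\s I$ with the lines $Z$ is a loose system. A perfect matching of it is safe and therefore empty. Thus $Z=\emptyset$, and $I$ is strongly maximal.
\end{proof}

The rest of this section proves Lemma \ref{l:perfect}.

\subsection{Finite matchability}\label{ss:finite}

\begin{proposition}\label{p:finite}
Suppose that $0$ is closed. For every matching $K$ and every finite set of vectors in $\s{Z(0)}$, some matching $K'\trianglerighteq K$ spans these vectors.
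\end{proposition}

A flower is \emph{critical} if no matching close to it spans it. A \emph{critical sequence} from $I=I_0$ is a finite list of triples $(\ell_i,m_i,C_i)$ such that $I_i+\ell_i$ is a critical flower with circuit $C_i$, $m_i\in C_i-\ell_i$, and $I_{i+1}=I_i+\ell_i-m_i$. Let $R(I)$ be the set of lines of $I$ that lie in a circuit of some critical sequence from $I$.

We write $I\preceq K$ if $I\trianglelefteq K$ and every critical sequence from $I$ is also one from $K$. This is a preorder, and $I\preceq K$ implies $R(I)\subseteq R(K)$.

A matching $K$ close to $I$ is \emph{reduced} over $I$ if there is no other matching $K'$ with $I\cap K\subseteq K'\subseteq I\cup K$ and $|K'|\ge|K|$. This implies $I\trianglelefteq K$. By maximizing $K'\cap I$, the matching $K'$ in Fact \ref{f:push} can be chosen reduced over $I$.

\begin{lemma}\label{l:reduced}
If $K$ is reduced over $I$, then $I\preceq K$. Consequently, if $R(I)=I$, then $I$ is safe.
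\end{lemma}
\begin{proof}
Let $I+\ell$ be a critical flower with circuit $C$, and let $m\in C-\ell$. Since $I\trianglelefteq K$, the set $K+\ell$ is a critical flower as well. Suppose that its circuit contains some $b\in K\sm I$, and push $K+\ell-b$ towards $I$. The result spans $I$, so it omits $\ell$. It also omits $b$, which contradicts that $K$ is reduced. Hence the circuit of $K+\ell$ is $C$.

By induction, it remains to show that $K_1=K+\ell-m$ is reduced over $I_1=I+\ell-m$. A counterexample $K'$ contains $C-m$ and a line of $I_1\sm K_1=I\sm K$. After pushing, we may assume $K'\trianglerighteq I_1$. Then $K'$ does not span $m$, so $K'+m-\ell$ is a matching. This again contradicts that $K$ is reduced.

If $R(I)=I$, then every matching reduced over $I$ contains $I$, so $I$ is safe.
\end{proof}

\begin{lemma}\label{l:circuit}
Let $J$ be a matching, and let $P$ be a set of lines close to $J$ that no matching close to $J$ spans. Then $P$ contains the circuit $C$ of a critical flower such that $C\cap J\subseteq R(J')$ for some $J'\succeq J$.
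\end{lemma}
\begin{proof}
Choose a matching $J_1$ close to $J$ that minimizes $\dim(\s{J\cup P\cup J_1}/\s{J_1})$, and put $X=J\cup P\cup J_1$. Call a matching $K\subseteq X$ \emph{optimal} if it is close to $J$ and $|K|\ge|J_1|$. By the choice of $J_1$, all optimal matchings have the same size. Moreover, every line of $X$ not spanned by an optimal matching forms a critical flower with it.

Take an optimal $K$ with $|K\sm P|$ minimal, and a line $\ell\in P$ not spanned by $K$. By minimality, the circuit $C$ of $K+\ell$ lies in $P$. Pick $c\in C\sm J$. From $K+\ell-c$ we obtain an optimal matching $J'\supseteq C\cap J$ that is reduced over $J$. Thus $J'\succeq J$.

Let $m\in C\cap J$. Pushing $J'$ towards $K+\ell-m$ is a critical sequence. It ends in a matching with the same span as $K+\ell-m$, so it deletes $m$. Hence $m\in R(J')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:finite}]
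Suppose that the proposition fails. Apply Lemma \ref{l:circuit} to the union of $K$ and finitely many two-dimensional lines spanning the given vectors. The resulting circuit has at least two lines, so there is a matching $K_0$ with $R(K_0)\ne\emptyset$. Fix a basis $\Omega$ of $V$ containing a basis of each line of $K_0$. Supports refer to $\Omega$.

We construct matchings $K_\xi=I_\xi\mathbin{\dot\cup}T_\xi$, starting with $I_0=\emptyset$. The sets $I_\xi$ increase, the sets $T_\xi$ strictly decrease, and the following hold.
\begin{enumerate}[label=(\alph*)]
\item $I_\xi\subseteq R(K_\xi)$, and every critical sequence from an earlier $K_\eta$ is one from $K_\xi$.
\item The supports of the lines in $I_\xi$ avoid those of the lines in $T_\xi$.
\end{enumerate}
When $T_\xi$ becomes empty, $K_\xi=R(K_\xi)\supseteq R(K_0)$ is a non-empty safe matching, which is a contradiction.

At a limit we take the union of the $I_\xi$ and the intersection of the $T_\xi$. At a successor, take a countable model $N$ containing $\Omega,I_\xi,T_\xi$. Choose $K_\xi=J^0\preceq J^1\preceq\cdots$ in $N$ such that, for each finite-dimensional $X\in N$ and all large $n$,
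\begin{equation}\label{e:max}
X\cap\s{R(J')}=X\cap\s{R(J^n)}\quad\text{whenever }J'\succeq J^n.
\end{equation}
This is done by maximizing the dimensions one at a time. Note that $J^n\sm N=K_\xi\sm N$. Put
\[ I_{\xi+1}=I_\xi\cup\Big(N\cap\bigcup_nR(J^n)\Big),\qquad T_{\xi+1}=T_\xi\sm N. \]
Then $K_{\xi+1}=(K_\xi\sm N)\cup\bigcup_nR(J^n)$.

In both cases (b) is clear. Write $K'$ for the new set. Let $J$ run through its approximations, which are the earlier $K_\eta$ or the $J^n$. Every line of $K'$ belongs to all late $J$, so $K'$ is a matching. For (a), we show that a sequence that is critical from all late $J$ is critical from $K'$.

A line in a circuit of this sequence belongs to $K'$ exactly if it belongs to all late $J$. Thus the exchanges can be performed on $K'$, with the same circuits. Denote the resulting matchings by $K'_i$ and $J_i$. Suppose that a matching $(K'_i\sm A)\cup B$ spans $K'_i+\ell_i$, where $A\subseteq K'_i$ and $B$ are finite. For late $J$ we have $A\subseteq J_i$, and the matching $Q=((K'_i\cap J_i)\sm A)\cup B$ spans $A+\ell_i$. The set $P=Q\cup(J\sm K')$ is close to $J$ and spans $J_i+\ell_i$. Therefore no matching close to $J$ spans $P$.

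In the limit case, $J\sm K'\subseteq T_\eta$ for $J=K_\eta$. For late $\eta$, these lines avoid the supports of $B$ and of the lines $\ell_j$. By (b), $P$ itself is then a matching, a contradiction.

In the successor case, Fact \ref{f:model} gives a projection $\pi$ of $V$ onto $V_N$ that kills the lines of $K_\xi\sm N$. Fix a finite-dimensional $X\in N$ containing the images of $B$ and of the $\ell_j$. Take $J=J^n$ with $n$ large, and let $C$ and $J'$ be given by Lemma \ref{l:circuit}. Since $Q$ is a matching, $C$ contains a line $t\in J\sm K'$. We have $t\in N$ and $t\notin R(J)$. Applying $\pi$ to the relation $\sum_{c\in C}v_c=0$ shows that
\[ w=\sum_{c\in C\cap J\cap N}v_c\in X. \]
Now $w\in\s{R(J')}$, but $w\notin\s{R(J)}$ because $v_t\ne0$. This contradicts \eqref{e:max}.
\end{proof}

\subsection{Hindrances}\label{ss:hind}

\begin{lemma}\label{l:swap}
Let $I$ be safe mod $U$, let $F=U+\s I$, and let $\ell\not\subseteq F+\s{Z(F)}$ be a line. Then $I+\ell$ is a flower mod $U$, and the matchings mod $F+\ell$ are those mod $F$. Moreover:
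\begin{enumerate}[label=(\roman*)]
\item For each $m$ in its circuit, $I'=I+\ell-m$ is safe mod $U$, and the matchings mod $U+\s{I'}$ are those mod $F$.
\item If $I+\ell$ is a matching mod a hyperplane $U'$ of $U$, then it is safe mod $U'$, and $U'+\s{I+\ell}=F+\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\ell\notin Z(F)$, the space $F+\ell$ has dimension one over $F$. It meets $F+\s{Z(F)}$ in $F$. This gives the first assertions. In particular, every matching mod $F$ is one mod $U+\s{I'}$, so $I'$ is safe. Conversely, let $B$ be a finite matching mod $U+\s{I'}$. By safety, at least $|B|$ lines of $B+\ell$ form a matching mod $F$. As $\ell\notin Z(F)$, this matching is $B$.

In (ii), the equality follows by counting dimensions over $U'+\s I$. A matching mod $U'$ becomes one mod $U$ after deleting at most one line. Now apply the safety of $I$ and add $\ell$.
\end{proof}

Suppose that $I$ is saturated mod $U$ and that $F=U+\s I$ is not full. Put $Z=Z(F)$. Choose $Y_1\subseteq\s Z$ with $F\oplus Y_1=F+\s Z$, and choose $Y_2$ such that $F\oplus Y_1\oplus Y_2$ is a hyperplane of $V$. With $Y=U\oplus Y_1\oplus Y_2$, we call $(I,Y)$ a \emph{hindrance} mod $U$.

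Write $H(I')=Y+\s{I'}$. The \emph{states} of the hindrance are defined recursively. First, $I$ is a state. If $I'$ is a state, $\ell\not\subseteq H(I')$, and $m$ lies in the circuit of $I'+\ell$ mod $U$, then $I'+\ell-m$ is a state. The next lemma shows that these sets $I'+\ell$ are indeed flowers mod $U$.

\begin{lemma}\label{l:state}
Every state $I'$ is safe mod $U$, and the matchings mod $F'=U+\s{I'}$ are those mod $F$. Furthermore, $F'\oplus Y_1=F'+\s Z$, and $H(I')=F'\oplus Y_1\oplus Y_2$ is a hyperplane. In particular, $H(I')\supseteq\s Z$.
\end{lemma}
\begin{proof}
Assume this for $I'$. Let $I''=I'+\ell-m$ and $F''=U+\s{I''}$. Lemma \ref{l:swap} gives the first sentence for $I''$, so $F''$ is closed. Every matching mod $F''$ is one mod $F'+\ell=F''+m$, and so does not span $m$ mod $F''$. Proposition \ref{p:finite} yields $m\not\subseteq F''+\s Z$. The rest follows from
\[ V=(F''+m)\oplus Y_1\oplus Y_2\quad\text{and}\quad F''\oplus Y_1\subseteq F''+\s Z\subsetneq(F''+m)\oplus Y_1.\qedhere \]
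\end{proof}

We call these flowers and their circuits the \emph{flowers} and \emph{circuits of the hindrance}. For such a flower $\Phi$, the space $\s\Phi\cap U$ has dimension at most one and lies in the span of the circuit. It is non-zero exactly if $\Phi$, or equivalently its circuit, is a matching of $V$. Its non-zero vectors are called \emph{points} of the flower and of the hindrance.

\begin{observation}\label{o:walk}
Let $J$ be a set of lines with $I\sm J$ finite. If $J$ contains no circuit of the hindrance, then $\s J\subseteq H(I')$ for some state $I'\subseteq I\cup J$. If the system is loose, then every hindrance has a point.
\end{observation}
\begin{proof}
Take a state $I'\subseteq I\cup J$ with $|I'\sm J|$ minimal. For the second statement, Proposition \ref{p:finite} gives a matching $J\trianglerighteq I$ with $Y+\s J=V$. It must contain a circuit of the hindrance.
\end{proof}

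\begin{lemma}\label{l:one}
Let $U$ be one-dimensional.
\begin{enumerate}[label=(\roman*)]
\item If $0$ is loose and $I$ is saturated mod $U$, then $U+\s I$ is loose.
\item If $U$ is loose and $0$ is full, then $0$ is good.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Otherwise there is a hindrance mod $U$, and one of its flowers is a matching. By Lemma \ref{l:swap}(ii) this flower is safe, although $0$ is closed.

(ii) Otherwise there is a hindrance $(I,Y)$ mod $0$. Delete at most one line of $I$ and apply Proposition \ref{p:finite} in $V/U$. We get a matching $J$ close to $I$ with $Y+\s J+U=V$. Some state $I'$ satisfies $\s J\subseteq H(I')$, so $U\not\subseteq H(I')$. Every matching extending $I'$ lies in $H(I')$ and is therefore a matching mod $U$. Hence $I'$ is safe mod $U$, so $I'=\emptyset$. But then $\s{Z(0)}\subseteq H(I')$, although $0$ is full.
\end{proof}

For the rest of this subsection the system is loose.

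\begin{lemma}\label{l:repair}
Let $I$ be a matching mod $U$ such that $U+\s I$ is a hyperplane of a loose subspace $F$. Then there is a matching $I'$ close to $I$ and disjoint from $Z(F)$ such that one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $I'$ is a matching mod $U$, $|I'|=|I|$, and $U+\s{I'}$ is good.
\item $U\cap\s{I'}\ne0$, and $U+\s{I'}$ is loose.
\end{enumerate}
\end{lemma}
\begin{proof}
By Proposition \ref{p:finite} there is a matching $J$ close to $I$ with $F\subseteq U+\s J$. We use induction on $|I\sm J|$. If $F_0=U+\s I$ is full, then it is good by Lemma \ref{l:one}(ii).

Otherwise $H=F_0+\s{Z(F_0)}$ is a hyperplane with $H\cap F=F_0$, because $H+F=V$. Pick $\ell\in J$ with $\ell\not\subseteq H$, and put $F'=F_0+\ell$. The matchings mod $F$, mod $F_0$ and mod $F'$ are the same. Thus $F'$ is loose and $Z(F')=Z(F)$. The set $I+\ell$ is a flower mod $U$. If it is a matching of $V$, then (ii) holds. If not, its circuit contains some $m\notin J$, and we apply the induction hypothesis to $I+\ell-m$ and $F'$.
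\end{proof}

\begin{corollary}\label{c:repair}
If $U$ is finite-dimensional, $I$ is a matching mod $U$, and $U+\s I$ is good, then there is a matching $J$ with $\s J$ loose and $I\sm J$ finite.
\end{corollary}
\begin{proof}
Extend $I$ so that $U+\s I$ is loose. If $U\ne0$, apply Lemma \ref{l:repair} with a hyperplane $U'$ of $U$. In case (ii), replace $U'$ by a complement of $U'\cap\s{I'}$ in $U'$. Now use induction on $\dim U$.
\end{proof}

\begin{lemma}\label{l:line}
For every two-dimensional line $\ell$ there is a matching $J$ with $\s J$ loose and $\ell\cap\s J\ne0$.
\end{lemma}
\begin{proof}
This is clear if $\ell$ is good. Otherwise take a hindrance $(I,Y)$ mod $\ell$ and a flower $\Phi$ of it that is a matching. Put $Z=Z(\ell+\s I)$ and pick $w\in\ell\sm\s\Phi$. By Lemmas \ref{l:swap} and \ref{l:state}, $\Phi$ is saturated mod $\s w$, and $F=\s w+\s\Phi$ satisfies $Z(F)=Z$. By Lemma \ref{l:one}(i), $F$ is loose.

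Lemma \ref{l:repair} with $U=0$ gives a matching $I'$ disjoint from $Z$ such that $\s{I'}$ is good and $|I'|=|I|+1$. Since $I$ is safe mod $\ell$, the set $I'$ is not a matching mod $\ell$. Thus $\ell\cap\s{I'}\ne0$, and we extend $I'$ to the required $J$.
\end{proof}

\begin{proposition}\label{p:block}
If a finite-dimensional subspace $A$ is not good, then there is a matching $J$ with $\s J$ loose and $A\cap\s J\ne0$.
\end{proposition}
\begin{proof}
Take a hindrance $(I,Y)$ mod $A$, and put $Z=Z(A+\s I)$. Any matching $K\trianglerighteq I$ becomes a matching mod $A$ after deleting at most $\dim A$ lines. By safety, there is a $B\subseteq K\cap Z$ such that $\s{I\cup B}$ has codimension at most $2\dim A$ in $\s K$. So $\s{I\cup Z}$ has finite codimension by Proposition \ref{p:finite}. If $D$ is a complement of $A+\s{I\cup Z}$, then $A+D+\s I$ is loose.

Corollary \ref{c:repair} now gives a matching $J$ with $\s J$ loose and $I\sm J$ finite. Choose such a $J$ minimizing the finite sum
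\[ \dim\big((A+\s{I\cup J})/\s J\big)+\dim\big(V/(A+\s{Z\cup J})\big). \]
Suppose that $A\cap\s J=0$. By Observation \ref{o:walk} there is a state $I'\subseteq I\cup J$ with $A+\s{Z\cup J}\subseteq H(I')$. Since $\s J$ is full, some $\ell\in Z(\s J)$ is not contained in $H(I')$. Note that $\ell\cap H(I')\subseteq A+\s{I'}$.

Lemma \ref{l:line}, applied in $V/\s J$, gives a matching $J'\supseteq J$ whose span is loose and contains a non-zero $v\in\ell$. If $v\in H(I')$, then the first summand decreases. Otherwise the second does. Neither increases, a contradiction.
\end{proof}

\subsection{The limit step}\label{ss:limit}

\begin{proposition}\label{p:limit}
If $N$ is an approachable model and $U\in N$ is good, then $U+V_N$ is good.
\end{proposition}

Until the proof of this proposition, let the system be loose and let $\kappa$ be an uncountable regular cardinal. A \emph{condition} is a triple $(U,I,\Lambda)$, where $\dim U<\kappa$, the matching $I$ is safe mod $U$, and $\Lambda$ is a set of fewer than $\kappa$ linear maps $V\to V$ that leave $U$ invariant. A condition $(U',I',\Lambda')$ \emph{extends} it if $U\subseteq U'$, $\Lambda\subseteq\Lambda'$, and every line of $I$ belongs to $I'$ or is contained in $U'$.

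\begin{lemma}\label{l:cond}
An increasing sequence of fewer than $\kappa$ conditions $(U_\alpha,I_\alpha,\Lambda_\alpha)$ has an upper bound with subspace $\bigcup_\alpha U_\alpha$. Every condition has an extension whose subspace contains any prescribed set of fewer than $\kappa$ vectors.
\end{lemma}
\begin{proof}
Let $U=\bigcup U_\alpha$, and let $I$ consist of the lines that belong to all late $I_\alpha$. Then $I$ is a matching mod $U$, and the lines of $I_\alpha\sm I$ are contained in $U$. Let $(I\sm A)\cup B$ be a matching mod $U$, where $A\subseteq I$ and $B\subseteq L\sm I$ are finite. For late $\alpha$, the set $(I_\alpha\sm A)\cup B$ is a matching mod $U_\alpha$. Hence a subset of $B$ of size at least $|B|-|A|$ extends $I_\alpha$ mod $U_\alpha$. One subset works cofinally often, and it extends $I$ mod $U$.

For the second statement, start with $(U,I,\Lambda)$. Fix a basis of $V$ containing bases of $U$ and of the lines of $I$. Consider the $\Lambda$-invariant coordinate subspaces $U'$ of dimension less than $\kappa$ that contain $U$ and the prescribed vectors, and that contain both or neither of the basis vectors of each line of $I$. It suffices to find one for which the lines of $I$ not contained in $U'$ form a safe matching mod $U'$.

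If there is none, we obtain a continuous chain $(U_\alpha)_{\alpha<\kappa}$ of such subspaces, together with witnesses $A_\alpha,B_\alpha$ to the failure of safety whose lines are contained in $U_{\alpha+1}$. Thus replacing $A_\alpha$ by $B_\alpha$ among the lines of $I$ not contained in $U_\alpha$ gives a matching mod $U_\alpha$, but no subset of $B_\alpha$ of size at least $|B_\alpha|-|A_\alpha|$ is a matching mod $U_\alpha+\s I$.

By Fodor's lemma, for infinitely many $\alpha$ the support of $B_\alpha$ meets $U_\alpha$ in the same finite set $X$. Take $|X|+1$ of these indices. Performing all their replacements on $I$ gives a matching mod $U$, as one checks in the successive quotients of the chain. By safety, at least $\sum(|B_\alpha|-|A_\alpha|)$ lines of $\bigcup B_\alpha$ form a matching mod $U+\s I$. After deleting at most $|X|$ of them, we have a matching mod $U+\s I+\s X$. For some $\alpha$ it still has at least $|B_\alpha|-|A_\alpha|$ lines in $B_\alpha$. These form a matching mod $U_\alpha+\s I$, a contradiction.
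\end{proof}

An \emph{obstacle} $c$ is a condition $(U_c,I_c,\Lambda_c)$ together with a hindrance $(I_c,Y_c)$ mod $U_c$. For a set $\cC$ of obstacles, a subspace $X$ and a condition $\rho$, let
\[ \Pi(\cC,X,\rho)=\s{p\in X:\ p\text{ is a point of some }c\in\cC\text{ extending }\rho}. \]
Let $\cC'$ be the set of those $c\in\cC$ whose points lie in $\Pi(\cC,U_c,\rho)$ for every $\rho$ extending $c$.

\begin{lemma}\label{l:ladder}
If $\cC'=\cC$, then $\cC=\emptyset$.
\end{lemma}
\begin{proof}
Suppose that $c_0\in\cC$. We shall find a non-empty safe matching.

We build an increasing sequence of obstacles $c_\beta\in\cC$ with data $U_\beta,I_\beta,\Lambda_\beta,Y_\beta$. For $\beta>0$ we also choose a flower $\Phi_\beta$ of $c_\beta$ with a point $p_\beta$, and a sequence of exchanges leading to $\Phi_\beta$. Pick $x_\beta\notin Y_\beta+\s{I_\beta}$. For $\gamma>\beta$ we require the following, as Lemma \ref{l:cond} allows.
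\begin{itemize}
\item $\Lambda_\gamma$ contains the projection onto $Y_\beta$ along $\s{I_\beta}+\s{x_\beta}$.
\item $U_\gamma$ contains $x_\beta$ and all lines in the circuits of the chosen exchanges and of $\Phi_\beta$.
\end{itemize}
Let $R_\beta$ be the set of lines of $I_\beta$ that lie in some circuit of $c_\beta$. Let $S_\beta$ be the set of lines of $\bigcup_{\alpha<\beta}R_\alpha$ that are contained in $U_\beta$. Let $Q_\beta$ be the span of the points of $c_\beta$.

We treat the indices $\beta$ in increasing order. As long as $Q_\beta$ is not contained in the span of $S_\beta$ and the points chosen so far, we append a new obstacle whose chosen point lies in $U_\beta$ but outside this span. This is possible since $c_\beta\in\cC'$. Each $\beta$ needs fewer than $\kappa$ new obstacles. By regularity, the process can be continued until every index has been treated, and the sequence has length at most $\kappa$.

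Put $I=\bigcup R_\beta$ and $P=\s{p_\beta:\beta>0}$. By the definition of extension, $\bigcup_{\gamma\ge\beta}I_\gamma$ is a matching mod $U_\beta$. It contains $I\sm S_\beta$, and its lines outside $I_\beta$ belong to $Z_\beta=Z(U_\beta+\s{I_\beta})$. It follows that $I$ is a matching, that the $p_\beta$ are independent mod $\s I$, and that
\begin{equation}\label{e:points}
Q_\beta\subseteq P+\s{S_\beta}.
\end{equation}
Write $H_\beta(I')=Y_\beta+\s{I'}$ for the states $I'$ of $c_\beta$.

\begin{claim}\label{c:points}
Every $H_\beta(I')$ contains every $Q_\delta$, and hence contains $P$.
\end{claim}
\begin{proof}
This is clear for $\delta\le\beta$. Let $\delta>\beta$. Since $c_\delta\in\cC'$, it suffices to consider a point $p$ of a flower $\Phi$ of an obstacle $c$ that extends $c_\delta$, where $U_c$ contains the lines of $I'\triangle I_\beta$. Let $S$ be the set of lines of $I'$ contained in $U_c$, and let $Y=Y_\beta\cap U_c$. The space $U_c$ contains $x_\beta$ and is invariant under the projection onto $Y_\beta$. Therefore $Y\oplus\s S$ is a hyperplane of $U_c$.

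Suppose that $p\notin H_\beta(I')$. Then $U_c=Y\oplus\s S\oplus\s p$, and $S\cup\Phi$ is a matching mod $Y$. Push it, mod $Y$, towards $S\cup I_c$, which contains $I'$. Call the result $J$. The set $J\sm S$ is larger than $I_c$ and has no line in $Z(U_c+\s{I_c})$. By safety it is not a matching mod $U_c$, so $p\in Y+\s J$. Thus $Y_\beta+\s J$ contains $\s{I'}$ and $p$, and equals $V$. But $J$ is a matching mod $U_\beta$ and $I_\beta\sm J$ is finite. This contradicts Observation \ref{o:walk}.
\end{proof}

\begin{claim}\label{c:safeP}
$I$ is safe mod $P$.
\end{claim}
\begin{proof}
Let $K$ be reduced over $I$ mod $P$. We show that $I\subseteq K$. Otherwise take the least $\beta$ with $R_\beta\not\subseteq K$. Then $S_\beta\subseteq K$, and $K\sm S_\beta$ is reduced over $I\sm S_\beta$ mod $W=P+\s{S_\beta}$. By Lemma \ref{l:reduced}, it is enough to show that the exchanges of $c_\beta$ give critical sequences from $I\sm S_\beta$ mod $W$.

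By \eqref{e:points}, the relation of every circuit of $c_\beta$ holds mod $W$. Performing the exchanges that lead to a state $I'$ turns $I\sm S_\beta$ into a subset of $I'\cup Z_\beta$. This set and $W$ lie in $H_\beta(I')$. By induction, every flower of $c_\beta$ therefore yields a flower mod $W$ with the same circuit.

Suppose that a close matching $J$ mod $W$ spans such a flower. The set $J\cup(I_\beta\sm R_\beta)$ contains no circuit of $c_\beta$, so it lies in some $H_\beta(I'')$. This hyperplane then contains $Y_\beta$ and a flower of $c_\beta$, which is impossible.
\end{proof}

We now replace the points $p_\gamma$ by their flowers. For $\gamma>0$, let $O_\gamma\subseteq R_\gamma$ be the finite set of lines of $I_\gamma$ in the circuits of the chosen exchanges and of $\Phi_\gamma$. Put $O'_\gamma=\Phi_\gamma\sm(I_\gamma\sm O_\gamma)$ and $I^-=I\sm\bigcup O_\gamma$. For a set $s$ of positive indices, let
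\[ K^s=I^-\cup\bigcup_{\gamma\in s}O'_\gamma\cup\bigcup_{\gamma\notin s}O_\gamma,\qquad P_s=\s{p_\gamma:\gamma\notin s}. \]
Let $K$ be the set $K^s$ for $s$ consisting of all positive indices. It is non-empty, because $c_0$ has a point and $S_0=\emptyset$.

Let $D_\gamma$ be the intersection of the hyperplanes $H_\gamma(I')$ over the states on the chosen way to $\Phi_\gamma$. It contains $U_\gamma$, every $Q_\delta$, and the lines of $I\sm O_\gamma$. Put $E_\gamma=\s{O_\gamma}\cap D_\gamma$. Modulo $Q_\gamma$, each flower has dimension one over the state before it and over the state after it, and lies in the hyperplane of neither. Following the exchanges, we get
\begin{equation}\label{e:E}
E_\gamma+Q_\gamma=(\s{O'_\gamma}\cap D_\gamma)+Q_\gamma.
\end{equation}
Expand a vector of $Q_\beta$ according to \eqref{e:points}. The vector and all its components outside $\s{O_\delta}$ lie in $D_\delta$. So its component in $\s{O_\delta}$ lies in $E_\delta$, and
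\begin{equation}\label{e:Q}
Q_\beta\subseteq P+\s{I^-\cap S_\beta}+\sum_{0<\delta<\beta}E_\delta.
\end{equation}
By induction on $\beta$, \eqref{e:E} and \eqref{e:Q} give, for every $s$,
\begin{equation}\label{e:Qs}
Q_\beta\subseteq P+\s{\ell\in K^s:\ell\subseteq U_\beta}.
\end{equation}

We show by induction that $K^s$ is a safe matching mod $P_s$ for every finite $s$. Claim \ref{c:safeP} is the case $s=\emptyset$. Let $\gamma$ be larger than all elements of $s$, and perform the chosen exchanges of $c_\gamma$ on $K^s$. At a state $I'$, the current matching and $P_s$ lie in $H_\gamma(I')$. By \eqref{e:Qs}, $Q_\gamma$ is spanned by $P_s$ and the current lines contained in $U_\gamma$. Hence every line not contained in $H_\gamma(I')$ forms a flower mod $P_s$ with the current matching, and its circuit contains the corresponding circuit of $c_\gamma$. So Lemma \ref{l:swap}(i) applies to each exchange. The relation of the last flower has value $p_\gamma$, and Lemma \ref{l:swap}(ii) shows that $K^{s+\gamma}$ is safe mod $P_{s+\gamma}$.

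In particular, $K$ is a matching. To prove that it is safe, put $E=P+\s{I^-}+\sum E_\gamma$. By \eqref{e:E} and \eqref{e:Qs} we have $E\subseteq\s K$. Also $Q_\gamma\subseteq E$ and $U_\gamma+E\subseteq D_\gamma$. Thus in $V/E$, the images of $\s{O_\gamma}$ and $\s{O'_\gamma}$ meet the image of $U_\gamma$ trivially. They lie in the image of $U_{\gamma+1}$, which we take to be $V$ if $\gamma$ is the last index. Choose a basis of $V/E$ that is adapted to this chain and contains bases of the images of all $\s{O'_\gamma}$. Let $\Delta_\gamma$ consist of its vectors added in the step from $U_\gamma$ to $U_{\gamma+1}$.

Let $(K\sm A)\cup B$ be a matching, where $A\subseteq K$ and $B\subseteq L\sm K$ are finite. Take a finite $s$ such that $K\cap K^s$ contains $A$ and spans $\s B\cap\s K$, and such that the support of $B$ avoids $\Delta_\gamma$ for positive $\gamma\notin s$. Consider $v\in\s B\cap(\s{K^s}+P_s)$. Its components in $\s{O_\gamma}$ for $\gamma\notin s$ vanish mod $E$, since the last one that did not would give $v$ a coordinate in $\Delta_\gamma$. Hence $v\in\s K$, and so $v\in\s{K\cap K^s}$.

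It follows that $(K^s\sm A)\cup B$ is a matching mod $P_s$. By safety, a subset of $B$ of size at least $|B|-|A|$ extends $K^s$. By the choice of $s$, it extends $K$. Thus $K$ is safe, although the system is loose.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:limit}]
Choose a matching $I\in N$ mod $U$ with $U+\s I$ loose. By Fact \ref{f:model}(i), it suffices to show that $U+\s I+V_N$ is good. So we may assume that the system is loose and $U=0$.

Let $(N_j)_{j<\delta}$ witness that $N$ is approachable. Let $\alpha$ be the least ordinal outside $N$, and let $\kappa$ be the least ordinal of $N$ above $\alpha$. Then $\delta\le\alpha=N\cap\kappa$. By elementarity, $\kappa$ is regular and uncountable, and every member of $N$ of size less than $\kappa$ is a subset of $N$.

Let $\cC_0$ be the set of all obstacles. Put $\cC_{\xi+1}=\cC'_\xi$, and take intersections at limits. By Lemma \ref{l:ladder}, some $\cC_\xi$ is empty. Say that $\rho$ \emph{settles} a finite-dimensional $X$ if $\Pi(\cC_\xi,X,\rho')=\Pi(\cC_\xi,X,\rho)$ for all $\xi$ and all extensions $\rho'$ of $\rho$. For each $d$ with $1\le d\le\dim X$, the least $\xi$ with $\dim\Pi(\cC_\xi,X,\rho)<d$ can only decrease when $\rho$ is extended. Hence every condition has an extension that settles $X$.

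For $j<\delta$, let $\rho_j$ be the $<$-least condition that extends the earlier ones, whose subspace contains $V_{N_j}$, and that settles the span of every finite subset of $V\cap N_j$. It exists by Lemma \ref{l:cond}. It belongs to $N$, so its subspace lies in $V_N$. The $\rho_j$ therefore have an upper bound $(V_N,I,\Lambda)$, and we may take $I$ saturated.

If $V_N+\s I$ is not full, we obtain an obstacle $c$. Each point $p$ of $c$ lies in some $X\subseteq V_N$ settled by $c$. If $c\in\cC_\xi$, then $p\in\Pi(\cC_\xi,X,c)=\Pi(\cC_\xi,X,\rho)$ for every extension $\rho$ of $c$, so $c\in\cC_{\xi+1}$. Thus $c$ lies in every $\cC_\xi$, a contradiction.
\end{proof}

\begin{corollary}\label{c:tower}
Let $\mathcal T$ be a set of pairs of subspaces. Suppose that for every good $U$ and every $z\in\cH(\chi)$ there is a countable approachable model $N\ni U,z$ with $(U,U+V_N)\in\mathcal T$. Then for every good $U$ there is a continuous chain from $U$ to $V$ with all its steps in $\mathcal T$.
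\end{corollary}
\begin{proof}
We prove the following by induction on the infinite cardinal $\lambda\le\theta$. For every good $U$ and every $z$, there is an approachable $N\ni U,z$ of size $\lambda$ with $\lambda\subseteq N$, and there is such a chain from $U$ to $U+V_N$. The case $\lambda=\aleph_0$ is the assumption, and the case $\lambda=\theta$ gives the corollary.

For uncountable $\lambda$, build a continuous chain $(N_j)_{j\le\lambda}$, starting from the countable case. Obtain $N_{j+1}$ by applying the hypothesis for $|j|+\aleph_0$ to $U+V_{N_j}$ and the parameter $(N_i)_{i\le j}$. Every $N_j$ is approachable, so $U+V_{N_j}$ is good by Proposition \ref{p:limit}, and the recursion continues. The model $N_\lambda$ is as required.
\end{proof}

\subsection{Promises}\label{ss:promise}

It remains to match $V_N$ perfectly mod $U$ for suitable countable $N$. Proposition \ref{p:finite} can span any given vector, but it may use lines outside $N$. We shall record only the part of their span that lies in $U+V_N$, and choose the lines later. Over an uncountable field this part need not belong to $N$, so we describe it by its Zariski closure over $N$.

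A \emph{family} is a non-empty irreducible Zariski closed subset of $X^d$, where $X\subseteq V$ is finite-dimensional and $d\ge0$. A tuple $a$ in a family $\cA\in N$ is \emph{$N$-generic} if it lies in no proper closed subset of $\cA$ that belongs to $N$. Every finite tuple $a$ from $V_N$ is $N$-generic in the smallest closed set in $N$ that contains it. This set is irreducible, since its components belong to $N$. We call it the \emph{family of $a$}.

Fix an algebraically closed extension $k^*$ of $k$ of transcendence degree $\aleph_0$, belonging to all models. Put $V^*=V\otimes k^*$, and identify the subspaces of $V$ with their extensions. This changes neither the matchings mod a subspace nor whether it is loose or good. All previous results apply to $V^*$.

Let $k_1\in N$ be a finitely generated extension of $k$ in $k^*$, and let $\cA$ be the family of $a$. The polynomials over $k_1$ that vanish on $\cA$ form a prime ideal. So there is a tuple $a^*\in N$ from $V^*$ that satisfies exactly these polynomials. We call $a^*$ a \emph{copy of $a$ over $k_1$}. The tuples $a$ and $a^*$ satisfy the same polynomials over $k_1$ that belong to $N$. Considering minors, we obtain
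\begin{equation}\label{e:copy}
\dim\big((W+\s a)/W\big)=\dim\big((W+\s{a^*})/W\big)
\end{equation}
for every subspace $W\in N$ of $V^*$ defined over $k_1$.

Let $N$ be countable, and let $F\in N$ be a good subspace of $V^*$ defined over $k_1$. Choose matchings $J_0\subseteq J_1\subseteq\cdots$ mod $F$ in $N$ such that each $F_n=F+\s{J_n}$ is loose. We arrange that for every finite-dimensional $X\in N$ and all large $n$, no further extension with loose span increases $\dim(X\cap F_n)$. By Proposition \ref{p:block}, $F_n+A$ is then good for every subspace $A\subseteq X\otimes k^*$. We call $J=N\cap\bigcup_nJ_n$ an \emph{exhaustive matching} over $F$ in $N$, with \emph{start} $J_0$.

\begin{lemma}\label{l:generic}
Let $J$ be such a matching, and let $a$ be a finite tuple from $V_N$ that is independent mod $F$. Suppose that $E\subseteq J$ is finite, $\s E\subseteq F+\s a$, and $J\sm E$ is a matching mod $F+\s a$. Then $F+\s{a^*}$ is good for every copy $a^*$ of $a$ over $k_1$.
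\end{lemma}
\begin{proof}
Take $n$ such that $E\subseteq J_n$ and $F_n+\s{a^*}$ is good. By Fact \ref{f:model}(i), $J_n\sm E$ is a matching mod $F+\s a$. By \eqref{e:copy}, it is also a matching mod $F+\s{a^*}$, and this space contains $\s E$. Adding $J_n\sm E$ to $F+\s{a^*}$ therefore gives the good space $F_n+\s{a^*}$.
\end{proof}

A triple $(U,N,g)$ is \emph{admissible} if $N$ is a countable approachable model, $U\in N$ is a subspace of $V$, $g$ is a finite tuple from $V_N$ independent mod $U$, and $U+\s{g^*}$ is good for a copy $g^*$ of $g$ over $k$.

\begin{lemma}\label{l:step}
Let $N$ be a countable approachable model, $U\in N$ a subspace of $V$, and $x\in V\cap N$. Let $F\in N$ be a good subspace of $V^*$ defined over $k_1$, with $U\subseteq F\subseteq U+V_N$. Then there are a finite tuple $a$ from $V_N$, a continuous chain $(U_\gamma)$ from $U+V_N$ to $V$, finite tuples $g_\gamma$ that are almost all empty, and a finite matching $G$ with the following properties.
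\begin{enumerate}[label=(\roman*)]
\item A copy $a^*$ of $a$ over $k_1$ is independent mod $F$, and $F+\s{a^*}$ is good and contains $x$.
\item One obtains a basis of $\s G$ by adding a vector of $U$ to each entry of $a$, and a vector of $U_\gamma$ to each entry of each $g_\gamma$.
\item For each $\gamma$, either $U_{\gamma+1}=U_\gamma+V_{N_\gamma}$ with $(U_\gamma,N_\gamma,g_\gamma)$ admissible, or $U_{\gamma+1}=U_\gamma\oplus\ell$ for a two-dimensional line $\ell$ and $g_\gamma$ is empty or a basis of $\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take an exhaustive matching $J$ over $F$ in $N$, with start $J_0$. Begin the chain by adding the lines of $J_0\sm N$ to $U+V_N$ one at a time. The space reached is $F+\s{J_0}+V_N$, which is good by Proposition \ref{p:limit}. By Corollary \ref{c:tower}, we can continue to $V$ with steps $U_{\gamma+1}=U_\gamma+V_{N_\gamma}$, where $U_\gamma\in N_\gamma$ is good and $N_\gamma$ is countable and approachable. For each such step, choose an exhaustive matching $J^\gamma$ over $U_\gamma$ in $N_\gamma$.

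The set $K=J\cup J_0\cup\bigcup J^\gamma$ is a matching mod $F$. Proposition \ref{p:finite}, applied mod $F+\s{J_0}$, gives a matching $K'$ mod $F$ that is close to $K$ and spans $K$ and $x$ mod $F$. Choose a basis of $V^*/F$ that is adapted to the chain and contains bases of the lines of $K$. Let $E\subseteq K$ be a finite set containing $K\sm K'$, such that the supports of $x$ and of $K'\sm K$ avoid the coordinates of $K\sm E$. Put $G=K'\sm(K\sm E)$. Then $F+\s G$ avoids these coordinates and contains $x$ and $\s E$.

Choose a basis of $\s G$ in $V$ adapted to the spaces $\s G\cap U_\gamma$. Its vectors in $U+V_N$ are congruent mod $U$ to a tuple $a$ from $V_N$. Those added in step $\gamma$ are congruent mod $U_\gamma$ to a tuple $g_\gamma$ from $V_{N_\gamma}$, or from the line of that step. This gives (ii).

We have $(F+\s G)\cap(U+V_N)=F+\s a$. So \eqref{e:copy} and Lemma \ref{l:generic}, applied with $E\cap J$, give (i). Similarly, $(U_\gamma+\s G)\cap U_{\gamma+1}=U_\gamma+\s{g_\gamma}$. Lemma \ref{l:generic}, applied with $E\cap J^\gamma$, gives the first alternative in (iii). For a step given by a line $\ell$, the tuple $g_\gamma$ is a basis of $\ell$ if $\ell\in E$, and is empty otherwise.
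\end{proof}

If $a$ arises in this lemma and $\cA$ is its family, we say that the pair $(U,\cA)$ is \emph{offered} at $N$.

Let $U\subseteq U'$ be subspaces of $V$. A countable sequence $\cA_1,\cA_2,\dots$ of families of tuples from $U'$ \emph{decomposes} $U'/U$ if the following hold.
\begin{enumerate}[label=(D\arabic*)]
\item For every $n$ there is a choice of $a_i\in\cA_i$ $(i\le n)$ whose entries are jointly independent mod $U$.
\item For every $v\in U'$ there is an $n$ such that $v\in U+\s{a_1,\dots,a_n}$ for every such choice.
\end{enumerate}

\begin{observation}\label{o:basis}
Suppose that tuples $a_i\in\cA_i$ are chosen in some order of type at most $\omega$. Suppose that each is generic over a model containing $U$, the decomposition and the earlier choices. Then their entries form a basis of $U'/U$.
\end{observation}
\begin{proof}
Fix $n$, and assume that the choices made so far extend to a choice as in (D1). The values of the next tuple that preserve this form a non-empty open set belonging to the model. Hence the generic choice preserves it.
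\end{proof}

\begin{lemma}\label{l:decomp}
If $(U,N,g)$ is admissible, then $(U+V_N)/(U+\s g)$ has a decomposition $(\cA_i)$ such that every $(U,\cA_i)$ is offered at $N$.
\end{lemma}
\begin{proof}
Enumerate $V\cap N$ as $x_1,x_2,\dots$. Starting from $U+\s{g^*}$, apply Lemma \ref{l:step} repeatedly. We obtain tuples $a_n$ with families $\cA_n$ such that $U+\s{g^*,a_1^*,\dots,a_n^*}$ is good and contains $x_n$. Here $a_n^*$ is a copy over the field generated by the coordinates of the earlier copies, and all the entries are independent mod $U$.

Let $\cA_0$ be the family of $g$. By induction on $n$, a polynomial over $k$ vanishes at $(g^*,a_1^*,\dots,a_n^*)$ exactly if it vanishes on $\cA_0\times\dots\times\cA_n$. So this product contains independent choices, and each of them spans $x_n$ mod $U$. The members of $\cA_0$ that extend to an independent choice form a non-empty open set in $N$, and this set contains $g$.
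\end{proof}

A \emph{plan} from $U$ is a continuous chain $(U_\gamma)$ from $U$ to $V$, together with the following data for each step $\gamma$, which we call a \emph{level}.
\begin{itemize}
\item A countable sequence $g_\gamma$ of \emph{given vectors} in $U_{\gamma+1}$, independent mod $U_\gamma$. It is empty for all but finitely many $\gamma$.
\item A decomposition of $U_{\gamma+1}/(U_\gamma+\s{g_\gamma})$. Each of its families is marked either as a \emph{promise} or as a \emph{line block}. A line block consists of a single tuple, which is a basis of a two-dimensional line.
\end{itemize}
For a set $\cP$ of pairs, the plan is a \emph{$\cP$-plan} if $(U_\gamma,\cA)\in\cP$ for every promise $\cA$ at every level $\gamma$.

Let $M\prec\cH(\chi_0)$ be countable, with $U,\cA\in M$. A \emph{$\cP$-realization} of $(U,\cA)$ at $M$ consists of an $M$-generic $a\in\cA$, a $\cP$-plan from $U+V_M$, and a finite matching $G$ that satisfy Lemma \ref{l:step}(ii).

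\begin{lemma}\label{l:fixed}
There is a set $\cP$ that contains all offered pairs and in which every pair has a $\cP$-realization at stationarily many $M$.
\end{lemma}
\begin{proof}
Let $\cP_0$ be the set of all pairs of a subspace and a family. Let $\cP_{\xi+1}$ consist of the pairs in $\cP_\xi$ that have a $\cP_\xi$-realization at stationarily many $M$. Take intersections at limits, and let $\cP$ be the final value.

Suppose that an offered pair lies in $\cP_\xi\sm\cP_{\xi+1}$, with $\xi$ minimal, and let it be offered at $N$. The ordinal $\xi$ is definable from the pair, so $\xi\in N$. Lemma \ref{l:decomp} turns the chain from Lemma \ref{l:step} into a plan all of whose promises are offered. By minimality, this gives a $\cP_\xi$-realization at $N\cap\cH(\chi_0)$. The set of all $M$ admitting such a realization belongs to $N$ and contains $N\cap\cH(\chi_0)$. Hence it is stationary, a contradiction.
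\end{proof}

\subsection{Keeping the promises}\label{ss:keep}

\begin{proposition}\label{p:countable}
For every good $U$ and every $z\in\cH(\chi)$ there are a countable approachable model $N\ni U,z$ and a matching $K$ mod $U$ with $U+\s K=U+V_N$.
\end{proposition}
\begin{proof}
All plans and realizations refer to the set $\cP$ of Lemma \ref{l:fixed}. By Corollary \ref{c:tower} and Lemma \ref{l:decomp}, there is a plan $\sigma_0$ from $U$ without given vectors.

\emph{Supports.} Consider a plan from $U$. Its \emph{positions} are pairs $(\gamma,i)$, where $(\gamma,0)$ stands for $g_\gamma$ and $(\gamma,i)$ for the $i$th family at level $\gamma$. Every $v\in U_\gamma$ has a finite \emph{support} below $\gamma$. By this we mean a finite set of positions whose tuples span $v$ mod $U$ whenever, at each level $\delta$, they are chosen independent mod $U_\delta$. Indeed, by (D2), finitely many positions at the top level of $v$ span it modulo the previous member of the chain. The remainder lies in a finite-dimensional space that does not depend on the choice, so induction applies.

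For every promise $b$ we define, by recursion on its level, a finite set $s(b)$ of lower positions and a stationary set $S(b)$. For each $M$ at which $b$ has a realization, fix one. Take supports of the vectors that it adds to the entries of $a$. Let $D_b(M)$ be the closure of their union under $b'\mapsto s(b')$. This set is finite by K\"onig's lemma. By Fodor's lemma for stationary families of countable sets, $D_b(M)\cap M$ has a constant value $s(b)$ on a stationary set $S(b)$. We make all choices using $<$, so that they depend only on the family of $b$ and on the part of the plan below its level.

\emph{The recursion.} We construct countable models $N_0\in N_1\in\cdots$ and plans $\sigma_n\in N_n$ from $U$. In round $n$, countably many levels of $\sigma_n$ are declared \emph{active}. In round $0$, these are the levels in $N_0$.

Suppose that $\sigma_n$ is known. Pick a promise $b$ that was active in an earlier round $m$ and has not yet been realized, and let $\gamma$ be its level in $\sigma_m$. Choose $N_n$ containing $z$, $\sigma_n$ and all earlier data, with $M=N_n\cap\cH(\chi_0)\in S(b)$. Realize $b$ at $M$ by the fixed tuple $a$, plan $\tau$ and matching $G$.

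The plan $\sigma_{n+1}$ consists of the part of $\sigma_m$ below $\gamma$, then a single level from $U_\gamma$ to $U_\gamma+V_M$ filled by given vectors, and then $\tau$. A level of $\sigma_{n+1}$ is active in round $n+1$ if it belongs to $N_{n+1}$ and either comes from $\tau$ or lies below $\gamma$ and outside $N_n$. If no promise is available, we choose $N_n$ without the requirement on $M$, put $\sigma_{n+1}=\sigma_n$, and let the levels in $N_{n+1}\sm N_n$ be active. By bookkeeping, every active promise is realized exactly once. The model $N=\bigcup N_n$ is approachable.

By Fact \ref{f:model}(ii), the active levels of round $n$ give the successive quotients of a filtration of $(U+V_{N_n})/(U+V_{N_{n-1}})$, where $V_{N_{-1}}=0$. Collect the given vectors, the vectors of the line blocks and the entries of the realized tuples at all active levels. By Observation \ref{o:basis}, they form a basis $\mathcal B$ of $(U+V_N)/U$.

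The finitely many levels of $\sigma_m$ that have given vectors all belong to $N_m$. So the given vectors in $\mathcal B$ are exactly those of the plans $\tau$. For $e\in\mathcal B$, let $\hat e=e$ if $e$ comes from a line block. Otherwise let $\hat e$ be the corresponding vector in the basis of $\s G$ provided by the realization. The vectors $\hat e$ lie in $V_N$, and they split into bases of the lines of the line blocks and bases of the spaces $\s G$. It suffices to show that they form a basis of $(U+V_N)/U$, since these lines and the matchings $G$ then form the required $K$.

Say that $e$ \emph{depends} on the members of $\mathcal B$ that occur in the expansion of $\hat e-e$ mod $U$. We show that there is no infinite sequence of dependencies. The map $e\mapsto\hat e$ is then unitriangular with respect to a well-founded relation, and so it is invertible.

\emph{Well-foundedness.} Compare the members of $\mathcal B$ first by round and then by level. Vectors of line blocks depend on nothing, and given vectors depend only on smaller members. Let $b$ be a promise active in round $n$ at level $\gamma$. It is enough to show that every sequence of dependencies starting at $b$ terminates or reaches a member smaller than those of $b$.

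Consider a position of $\sigma_n$ at a level $\delta<\gamma$. Call it \emph{old} if $\delta\in N_n$. Every tuple at an old position lies in $U_\gamma\cap V_{N_n}$, so its expansion involves only smaller members. Call the position \emph{new} if it is not old and $\delta$ is active in a round whose plan agrees with $\sigma_n$ up to and including $\delta$. New positions carry no given vectors. Call $b$, or a new promise $b'$, \emph{sound} if the closure of its set $s(\cdot)$ under $s$ consists of old and new positions. The promise $b$ is sound, since this closure lies in $N_n$.

Let a sound promise $b'$ be realized at $M=N_r\cap\cH(\chi_0)$. The positions of $D_{b'}(M)$ that lie in $M$ belong to $s(b')$. The others belong to $N_{r+1}\sm N_r$ and lie below the level of $b'$, so they are active in round $r+1$. Thus $D_{b'}(M)$ consists of old and new positions. Since it is closed under $s$, its new promises are sound.

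Consequently, the vectors of $b'$ depend only on members smaller than those of $b$, on line blocks, and on sound promises of lower level than $b'$. Levels cannot decrease forever, which completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:perfect}]
In a loose system, $0$ is good. By Proposition \ref{p:countable} and Corollary \ref{c:tower}, there is a continuous chain $(U_\gamma)$ from $0$ to $V$ such that $U_{\gamma+1}=U_\gamma+\s{K_\gamma}$ for matchings $K_\gamma$ mod $U_\gamma$. Their union is a perfect matching.
\end{proof}

By Claim \ref{c:reduction}, this proves Theorem \ref{t:main}.

\section{Consequences}\label{s:app}

\subsection{The structural form of Lov\'asz's theorem}

\begin{proof}[Proof of Theorem \ref{t:structure}]
Write $d_j$ and $e_j$ for the two dimensions in the statement. For finite $L$, equality in Theorem \ref{t:lovasz} can be rewritten as
\[ \Big(\dim T-\sum_jd_j\Big)+\sum_j\Big\lfloor\frac{d_j+e_j}2\Big\rfloor=0. \]
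All terms are non-negative, so the assertion follows in this case.

In general, let $I$ be strongly maximal. The finite sets $X\subseteq L$ for which $I\sm X$ is a matching mod $\s X$ are cofinal among the finite subsets of $L$. For each of them, $I\cap X$ is a maximum matching of $X$, so we can choose a subspace $T_X$ and a partition as above. Take an ultrafilter on these sets $X$ that contains $\{X:\ell\in X\}$ for every $\ell\in L$. Let $k'$ be the corresponding ultrapower of $k$.

Put two lines in the same part if they are in the same part for almost all $X$. A vector of $V\otimes k'$ is represented by vectors $v_X$ from a fixed finite-dimensional space. Let $T'$ consist of those with $v_X\in T_X$ for almost all $X$. The intersection of a finite-dimensional space with $\s I$ is spanned by finitely many lines of $I$. Hence the required conditions pass to the limit, and they hold for $T'$ in $V\otimes k'$.

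It remains to return to $k$. Put $T=T'\cap V$. Comparing components in $\bigoplus\s{I_j}$ gives
\[ T=\bigoplus_j(T\cap\s{I_j})\quad\text{and}\quad V\cap(\s{I_j}+T')=\s{I_j}+T. \]
So every part with $e_j=0$ for $T'$ is still valid for $T$. Call $j$ \emph{irrational} if $\s{I_j}$ meets $T'$ non-trivially but meets $T$ trivially. Let $W$ be the sum of $T$ and the spaces $\s{I_j}$ with $j$ irrational. Then $T'\subseteq W\otimes k'$.

Suppose that $e_j=1$ for $T'$ and that $\s{L_j}\not\subseteq\s{I_j}+W$. Then the hyperplane $\s{L_j}\cap(\s{I_j}+T')$ of $\s{L_j}\otimes k'$ is the extension of $\s{L_j}\cap(\s{I_j}+W)$. It is thus defined over $k$, and this part is valid for $T$. Merge all other parts with $e_j=1$ and all irrational parts into a single part. For this part, both dimensions are zero.
\end{proof}

\subsection{Matroid intersection}

\begin{corollary}
Let $M_1$ and $M_2$ be finitary matroids on $E$ represented over a common field. Then there are a common independent set $I$ and a set $X\subseteq E$ such that $I\cap X$ spans $X$ in $M_1$ and $I\sm X$ spans $E\sm X$ in $M_2$.
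\end{corollary}
\begin{proof}
If $e$ is represented by $u_e$ and $w_e$, assign to it the line $\s{(u_e,0),(0,w_e)}$. The matchings are the common independent sets. Let $I$ be a strongly maximal one. It has no augmenting path in Edmonds' exchange digraph (see \cite[Section 2]{J24}). The set $X$ of elements reachable from $E\sm\mathsf{span}_{M_2}(I)$ is therefore as required.
\end{proof}

Here $I\cap X$ is a base of $M_1\!\upharpoonright\!X$ that is independent in $M_2/(E\sm X)$. The matroidal Hall's condition of \cite{J24} says that in this situation $M_2/(E\sm X)$ has an $M_1$-independent base. Its union with $I\sm X$ is an $M_1$-independent base of $M_2$. So for these matroids, the finite matchability proved in \cite{J24} improves to matchability.

\subsection{Packing paths}

\begin{proof}[Proof of Theorem \ref{t:mader}]
We use the representation from \cite[Chapter 73]{Sch}. Call the vertices in $\bigcup\cS$ \emph{terminals}. Take a field $k$ large enough to choose distinct one-dimensional subspaces $b_S$ of $k^2$ for $S\in\cS$. Put $V_v=k^2/b_S$ for $v\in S$, and $V_v=k^2$ for the other vertices. To an edge $uv$ assign the image of the map $k^2\to\bigoplus_vV_v$ that places $x$ at $u$ and $-x$ at $v$.

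A cycle gives a relation among these lines. In a forest, relations correspond to choices of vectors in the spaces $b_S$ at finitely many terminals that sum to zero in each component. Thus an edge set is a matching exactly if it is a forest in which each component has at most two terminals, and no two from the same $S$. Let $F$ be a strongly maximal matching. Let $\cP$ consist of the paths joining the terminals in those components of $F$ that have two.

Suppose that $\cP$ is not strongly maximal. Since paths are finite, there is then a larger system $\cP'$ close to $\cP$. Choose a finite vertex set $W$ containing the paths of $\cP\triangle\cP'$. We can arrange that every component of $(V(G),F)$ that meets $W$ does so in a connected subgraph, which contains all terminals of that component and a vertex of one of these paths.

Let $W$ contain $t$ terminals, $p$ paths of $\cP$ and $p'>p$ paths of $\cP'$. The forest $F[W]$ has at most $|W|-t+p$ edges. Every component of $G[W]$ contains a terminal. So the $p'$ paths and the remaining terminals extend to a spanning forest $F'$ of $G[W]$, with exactly one of them in each component. It has $|W|-t+p'$ edges. Replacing $F[W]$ by $F'$ gives a matching larger than $F$, a contradiction.

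We turn to Conjecture \ref{c:joo}. For vertex-disjoint paths, let $\cS$ consist of the singletons of $T$. For internally disjoint paths, split each $t\in T$ into a set $S_t$ of vertices of degree one, and take $\cS=\{S_t:t\in T\}$.

For edge-disjoint paths, use the same $\cS$ in the graph with vertex set $E(G)\cup\bigcup\cS$. In it, two edges are adjacent if they share a vertex outside $T$, and each terminal is adjacent to its edge. Edge-disjoint $T$-paths correspond to disjoint $\cS$-paths. The vertex set of every $\cS$-path contains that of one arising from a $T$-path. Shrink each member of a strongly maximal system in this way. A finite improvement of the new system would meet only finitely many of the old paths, and shrinking just those would give an improvement of the old system. So the new system is strongly maximal.
\end{proof}

Finally we state the structural form of Mader's theorem. A \emph{Mader partition} of $V(G)$ consists of a set $U_0$ and further parts $U_i$ such that every $\cS$-path avoiding $U_0$ uses an edge inside some $U_i$. For $i\ne0$, let $B_i$ be the set of vertices of $U_i$ that are terminals or have a neighbour outside $U_0\cup U_i$. Mader's theorem \cite{Mader} says that in a finite graph, the maximum number of disjoint $\cS$-paths is the minimum of $|U_0|+\sum_i\lfloor|B_i|/2\rfloor$ over all Mader partitions.

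\begin{corollary}
For every graph and every $\cS$ there are a system $\cP$ of disjoint $\cS$-paths and a Mader partition with the following property. From each path one can choose either one vertex of $U_0$ or two vertices of the same $B_i$, so that all of $U_0$ and all but at most one vertex of each $B_i$ are chosen.
\end{corollary}
\begin{proof}
Let $\cP$ be strongly maximal. Consider the finite vertex sets $W$ that contain or avoid each path of $\cP$. The paths inside $W$ form a maximum system in $G[W]$, so we can take a Mader partition of $G[W]$ attaining equality. From a path that meets $U_0$, choose a vertex of $U_0$. From any other path, choose the ends of a non-trivial maximal subpath inside some $U_i$. By the equality, these choices are as required in $G[W]$. Each path admits only finitely many choices, and we pass to the limit along an ultrafilter as in the proof of Theorem \ref{t:structure}.
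\end{proof}

\end{document}
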